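\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\RP}{{\mathbb R}{\rm P}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\id}{{\rm id}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\gr}{{\rm gr}}

\begin{document}

\title[On $v_1$-periodic exponents]{On the $v_1$-Periodic Exponents of the Suspensions of the Projective Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $v_1$-periodic homotopy groups of the mod $2$ Moore spaces have an exponent. The same is proved, at every prime, for all double suspensions of finite order and all rationally elliptic finite double suspensions.
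\end{abstract}

\maketitle

\section{Introduction}
A space has \emph{exponent} $p^c$ if $p^c$ annihilates the $p$-torsion in its homotopy groups. Let $P^n(q)=S^{n-1}\cup_qe^n$. For odd $p$, the work of Cohen, Moore and Neisendorfer~\cite{CMN,N} gives the exponent $p^{r+1}$ for $P^n(p^r)$. For $p=2$ and $r\geq2$, exponents were found by Cohen~\cite{Cohen} and Theriault~\cite{Theriault}. These arguments split smash products of Moore spaces into Moore spaces, and so they fail for $P^n(2)=\Sigma^{n-2}\RP^2$. The homotopy groups of this space contain elements of order $8$~\cite{CW}, and the upper bounds of Barratt~\cite{Barratt} grow with the degree. Wu~\cite{Wu} obtained a uniform bound on one family of classes: the co-$H$-maps from double suspensions to $P^3(2)$ have order at most $2$.

The problem is a case of two conjectures. Barratt's conjecture says that $\Sigma^2X$ has exponent $p^{r+1}$ if its identity map has order $p^r$; its weak form asks for any exponent at all (see~\cite{YH} for a recent account). One half of Moore's conjecture says that a simply connected finite complex has an exponent if it is \emph{elliptic}, that is, if its rational homotopy is finite dimensional. In this article we prove the $v_1$-periodic versions of these two finiteness statements for double suspensions, and we treat $P^3(2)$ as well.

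Let $\Phi$ be the Bousfield--Kuhn functor of height one at the prime $p$. The spectrum $\Phi X$ carries the $v_1$-periodic homotopy of $X$. Let $K$ be $p$-complete complex $K$-theory and let $K\Phi X$ be the $K(1)$-localization of $K\wedge\Phi X$. We say that an integer annihilates a spectrum if it annihilates the identity map.

\begin{thm}\label{theorem1.1}
Let $p=2$.
\begin{enumerate}
\item[1)] For every $n\geq3$, the spectrum $\Phi P^n(2)$ is annihilated by $2^{34}$.
\item[2)] For $n\geq13$, the spectrum $K\Phi P^n(2)$ is annihilated by $4$ and $\Phi P^n(2)$ is annihilated by $64$.
\end{enumerate}
\end{thm}

\begin{thm}\label{theorem1.2}
For every prime $p$ and every $r\geq1$ there is an integer $c(p,r)$ with the following property. If $X$ is a pointed $CW$-complex and $p^r$ annihilates the identity map of $\Sigma^2X$, then $p^{c(p,r)}$ annihilates $\Phi\Sigma^2X$.
\end{thm}

\begin{thm}\label{theorem1.3}
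Let $X$ be a finite complex such that $\Sigma^2X$ is elliptic. Then, for every prime $p$, some power of $p$ annihilates $\Phi\Sigma^2X$.
\end{thm}

In terms of homotopy groups with coefficients, these theorems give

\begin{cor}\label{corollary1.4}
Let $Z$ be one of the spaces in Theorems~\ref{theorem1.1}--\ref{theorem1.3}. There is an integer $c$ such that, for every finite complex $A$ of type $1$ with a $v_1$-self map $v$, every $t\geq2$ and every $x\in[\Sigma^tA,Z]$, the class $p^cx$ is annihilated by a power of $v$.
\end{cor}

The $v_1$-periodic homotopy of odd primary Moore spaces was computed by Thompson~\cite{Thompson}. Heuts~\cite{Heuts} expressed $\Phi$ of a highly suspended torsion complex as a sum of spectral Lie powers $L_n$, and he asked whether $\Phi$ of a suspension of type $1$ has an exponent (the height one case of~\cite[Question (B1)]{Heuts2}). Theorem~\ref{theorem1.2} answers this for double suspensions. It rests on the following statement, in which Barratt's bound holds exactly.

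\begin{thm}\label{theorem1.5}
Let $M$ be a $K(1)$-local $K$-module with $p^r\pi_*M=0$. Then $p^{r+1}$ annihilates the Lie power $L_n(M)$, formed over $K$, for every $n\geq1$.
\end{thm}

The new part of Theorem~\ref{theorem1.5} is the prime $2$, and its proof goes as follows. We do not attempt to split the Lie powers. Instead we polarize $L_{2m}(M)$ into a sum of tensor powers and \emph{second} Lie powers, and show that polarization is injective on the homotopy groups of a Moore module. This is checked in a spectral sequence, by means of the elimination method of~\cite{CMN,Cohen} and of operations that are the height one case of those studied by Brantner~\cite{Brantner}. We then pass from high suspensions to low ones with the Hilton--Milnor theorem, following an idea of Barratt~\cite{Barratt}.

We should say what is not proved. We do not obtain an exponent for the full homotopy groups of $P^n(2)$, since classes of higher chromatic height are not controlled. The constants in Theorems~\ref{theorem1.1} and~\ref{theorem1.2} for $\Phi$ itself are larger than those that Barratt's conjecture predicts.

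Spaces are pointed and localized at $p$. We write $Y^{(k)}$ for the $k$-fold smash power of $Y$, $[q]$ for the degree $q$ map of a suspension, $D_n$ for the $n$-th Goodwillie layer of the identity functor, and $\Z_2$ for the $2$-adic integers.

Section~\ref{section2} contains preliminary lemmas. Theorem~\ref{theorem1.5} is proved in Section~\ref{section3}. Section~\ref{section4} gives two further properties of $K\Phi$, from which Theorems~\ref{theorem1.1}--\ref{theorem1.3} are deduced in Section~\ref{section5}. Section~\ref{section6} contains examples.

\section{Preliminary Lemmas}\label{section2}
\subsection{The Functor $\Phi$}
The functor $\Phi$ takes pointed spaces to $K(1)$-local spectra. It preserves finite homotopy limits and filtered homotopy colimits, and
\begin{equation}\label{eq:periodic}
v^{-1}\pi_*(X;A)\cong[\Sigma^\infty A,\Phi X]_*
\end{equation}
for $A$ and $v$ as in Corollary~\ref{corollary1.4}; see~\cite{Bousfield,Kuhn}.

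Let $\calC$ be the $\infty$-category of $K(1)$-local $K$-modules, with the localized tensor product. By Bott periodicity, we regard homotopy groups in $\calC$ as graded by parity.

\begin{lem}\label{lemma2.1}
Let $M\in\calC$ with $p^e\pi_*M=0$. Then $M$ is a direct sum of modules $K/p^s$ and $\Sigma K/p^s$ with $s\leq e$, and $p^e\cdot\id_M=0$ in $\calC$.
\end{lem}
\begin{proof}
The group $\pi_*M$ is a direct sum of cyclic groups, and a generator of order $p^s$ extends to a map from $K/p^s$ or $\Sigma K/p^s$. This gives the decomposition. The self map $p^s$ of $K/p^s$ is null because $\pi_1(K/p^s)=0$.
\end{proof}

A filtered colimit of modules as in Lemma~\ref{lemma2.1}, with $e$ fixed, is already $p$-complete. So the hypothesis of the lemma passes to filtered colimits in $\calC$.

For a map of spaces $g$, let $e(g)$ be the least $e$ such that $p^eK\Phi(g)=0$ in $\calC$, with $e(g)=\infty$ if there is none. Put $e(X)=e(\id_X)$. If $g$ factors through $Z$, then $e(g)\leq e(Z)$.

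\begin{lem}\label{lemma2.2}
If $e(X)\leq e$, then $\Phi X$ is annihilated by $p^{2e}$ for odd $p$ and by $2^{2e+2}$ for $p=2$.
\end{lem}
\begin{proof}
For odd $p$, the $K(1)$-local sphere is the fibre of a self map of a retract of $K$. For $p=2$, it is the fibre of a self map of $2$-complete $KO$, and $2\cdot\id_{KO}$ factors through $K$. Smash these fibre sequences with $\Phi X$.
\end{proof}

\subsection{Spectral Lie Powers}
Let $\partial_n$ be the $n$-th derivative of the identity functor and let $\calL_n=\Sigma^{-1}\partial_n\wedge S^n$, where $\Sigma_n$ permutes the coordinates of $S^n$. For an object $M$ of $\calC$, or a filtered object of $\calC$, put
$$
L_n(M)=(\calL_n\wedge M^{\otimes n})_{h\Sigma_n},\qquad L(M)=\bigoplus_{n\geq1}L_n(M).
$$
The spectrum $\calL_n$ is a wedge of $(n-1)!$ copies of $S^0$. By Ching~\cite{Ching}, $L$ is a monad, and the induced operad structure on the groups $H_0(\calL_n)$ is that of the Lie operad. In particular, each multilinear bracket of length $n$ gives a natural map $M^{\otimes n}\to L_n(M)$.

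\begin{thm}[Heuts {\cite[Theorem 2.13]{Heuts}}]\label{theorem2.3}
If $A$ is a finite complex of type $1$ with a $v_1$-self map, then $\Phi\Sigma^2A$ is the $K(1)$-localization of $\bigoplus_nD_n(\Sigma^2A)$. Hence $K\Phi\Sigma^2A\simeq\Sigma L(K\wedge\Sigma A)$.
\end{thm}

We also use the Hilton--Milnor theorem for $L$ (compare~\cite{AB}). The basic products $w$ on $k$ letters, together with the monad structure, give an equivalence
\begin{equation}\label{eq:HM}
\bigoplus_wL(M^{w})\simeq L(M_1\oplus\cdots\oplus M_k),
\end{equation}
where $M^w$ is the tensor product of the $M_i$ that occur in $w$. Indeed, in each multidegree this map comes from an equivariant map between wedges of $0$-spheres. That map is a homology isomorphism by the corresponding theorem for free Lie rings.

An equivariant map into $(\Sigma_n)_+\wedge S^0$ is the same as a nonequivariant map into $S^0$. If the source is a wedge of $0$-spheres, such a map is determined by its effect on homology. So the inclusion of the Lie operad in the associative operad is realized by natural maps
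$$
h\colon L_n(M)\to M^{\otimes n},
$$
and these commute up to homotopy with the monad structures of $L$ and of the tensor algebra. In particular, $h$ sends brackets to graded commutators.

\subsection{Differential Lie Rings}
Let $U$ be a free $\Z_2$-module graded by parity, and let $T(U)$ be its tensor algebra. Let $\fl(U)\subseteq T(U)$ be the submodule spanned by $U$ and its iterated graded commutators. Let $\fg(U)$ be spanned by $\fl(U)$ and the squares of the odd elements of $\fl(U)$. A subscript $n$ denotes tensor length.

Lazard's elimination theorem states that
$$
\fg(U'\oplus U'')=\fg(U')\oplus\fg(T(U')\otimes U''),
$$
and likewise for $\fl$, where $T(U')\otimes U''$ is embedded by the adjoint action. Moreover $T(U'\oplus U'')=T(T(U')\otimes U'')\otimes T(U')$ as modules. Iteration gives the following standard facts. The module $\fg(U)$ is a direct summand of $T(U)$. It has a basis consisting of the basic products $w$ and the squares $w^2$ of the odd ones, and $\fl(U)$ has the basis consisting of these $w$ and $2w^2$. Thus $\fg$ and $\fl$ have the same odd part, $2\fg\subseteq\fl$, and squaring induces an isomorphism
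\begin{equation}\label{eq:square}
\fl(U)^{\rm odd}/2\cong\fg(U)/\fl(U).
\end{equation}

Call a complex \emph{elementary} if it has a basis $v,u$ with $\partial v=u$. If $U$ is a sum of elementary complexes, we extend $\partial$ to an odd derivation of $T(U)$. Then $\partial\fg\subseteq\fl$, since $\partial(y^2)=[\partial y,y]$ for odd $y$.

\begin{lem}\label{lemma2.4}
Let $U$ be a sum of elementary complexes. Then every cycle in $\fl(U)$ lies in $\partial\fg(U)$.
\end{lem}
\begin{proof}
We argue by induction on the tensor length $n$, for all $U$ at once. We may assume that $U$ has finite rank. If $U=U'\oplus U''$, then $T^+(U')\otimes U''$ is again a sum of elementary complexes. By elimination, the part of $\fg_n(U)$ complementary to $\fg_n(U')\oplus\fg_n(U'')$ has length less than $n$ in the new generators. So we may assume that $U$ is elementary. We call tensor length in $u,v$ the \emph{weight}, and the number of letters $u$ the \emph{filtration}.

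The case $n=1$ is clear. For $n=2$, the cycles in $\fl_2$ are the multiples of $[u,u]=\partial[v,u]$ if $v$ is even, and of $[u,v]=\partial(v^2)$ if $v$ is odd. Let $n\geq3$.

Put $e_i=\ad(v)^{i-1}u$ and let $E$ be the span of the $e_i$. Then $\fg(U)=\fg(v)\oplus\fg(E)$, and $\fg_n(v)=0$. For even $v$, the Leibniz rule gives
\begin{equation}\label{eq:de}
\partial e_i=\sum_{0<a<i}\binom{i-1}{a}[e_a,e_{i-a}].
\end{equation}
For odd $v$, the same calculation with $v^2$ and $e_2$ in place of $v$ and $u$ gives
\begin{equation}\label{eq:de2}
\partial e_{2i}=-\sum_{0<a<i}\binom{i-1}{a}[e_{2a},e_{2i-2a}].
\end{equation}
Modulo $2$ the signs disappear, and for both parities $\partial e_i\equiv\sum_a\binom{i}{a}e_ae_{i-a}$. So $T(E)/2$ is the cobar construction on the coalgebra $\F_2[t]$ with $t$ primitive. The dual algebra is exterior on generators of weights $2^k$. Hence the homology of $T(E)/2$ is the polynomial algebra on the cycles $e_{2^k}$, $k\geq0$.

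Let
$$
\pi\colon T(E)\to A=\bigotimes_{k\geq0}T(e_{2^k})
$$
be the algebra map that kills the other $e_i$, and let $\fb$ be the kernel of $\pi$ on $\fg(E)$. Eliminating $e_1,e_2,e_4,\ldots$ in turn, we obtain a free module $U_\infty$ in weights at least $3$ such that $\fb=\fg(U_\infty)$ and $\fb\cap\fl(U)=\fl(U_\infty)$. Moreover $T(E)\cong B\otimes A$ as a left module over $B=T(U_\infty)$.

The quotient $\fg(E)/\fb$ lies in filtrations $1$ and $2$ and in weights that are powers of $2$. An element of $\fb$ of filtration $1$ has weight not a power of $2$. Since $\partial$ preserves weight and raises filtration by one, $\fb$ is closed under $\partial$. Thus $B$ and $\ker\pi=B^+T(E)$ are subcomplexes.

The induced differential on $A/2$ is zero, so $\pi$ is a quasi-isomorphism modulo $2$. The acyclic complex $\ker\pi/2$ has a filtration with quotients $(B_i\otimes A)/2$, where $B_i$ is the weight $i$ part and $i\geq1$. By induction on $i$, each $B_i/2$ is acyclic. Filtering $B^+$ by its powers, a second induction shows that the complex of indecomposables $B^+/(B^+)^2$ is acyclic modulo $2$. It is therefore a sum of elementary complexes.

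Lift their top generators to elements $y_j\in U_\infty$, and let $Q\subseteq\fl(U_\infty)$ be spanned by the $y_j$ and $\partial y_j$. Then $Q$ is a sum of elementary complexes that maps isomorphically onto the indecomposables. So $B=T(Q)$, $\fb=\fg(Q)$ and $\fl(U_\infty)=\fl(Q)$.

Now let $z\in\fl_n(U)$ be a cycle. If $n$ is not a power of $2$, then $z\in\fl(Q)$. If $n$ is a power of $2$, then $\pi z=\lambda e_n+\mu[e_{n/2},e_{n/2}]$. The number $\binom{2a-1}{a}$ is odd when $a$ is a power of $2$. So by~\eqref{eq:de} and~\eqref{eq:de2}, $\pi\partial e_n$ is a unit multiple of $[e_{n/2},e_{n/2}]$. It follows that $\lambda=0$, and that $z$ lies in $\fl(Q)$ after subtracting a multiple of $\partial e_n$. In both cases we are left with a sum of cycles of length less than $n$ in $Q$, and the induction hypothesis applies.
\end{proof}

\section{Proof of Theorem~\ref{theorem1.5}}\label{section3}
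Until Subsection~\ref{subsection3.4} we take $p=2$.

\subsection{Calculations for Free Modules}
Let $M$ be a finite sum of copies of $K$ and $\Sigma K$. Write $U=\pi_*M$ and $\Pi_n=\Pi_n(M)=\pi_*L_n(M)$.

\begin{lem}\label{lemma3.1}
Let $M$ have rank one, with generator $x$.
\begin{enumerate}
\item[1)] If $x$ is even, then $\Pi_2$ is free on one odd class $\Psi x$, and $\Pi_n=0$ for $n>2$.
\item[2)] If $x$ is odd, then $\Pi_2$ is free on two even classes $[x,x]$ and $\theta x$, with $h\theta x=x^2$. The module $\Pi_4$ is free on one odd class, and $\Pi_n=0$ for $n\neq1,2,4$.
\end{enumerate}
\end{lem}
\begin{proof}
If $x$ is even, then $L_2(M)$ is the localization of $K\wedge\Sigma^{-1}\RP^\infty$. If $x$ is odd, it is the localization of $K\wedge\Sigma^{-2}\RP^\infty_+$, the class $[x,x]$ is the class of a point, and $h$ is the transfer up to sign. The ring $K^0(\RP^\infty_+)$ has the basis $1,\xi-1$, where $\xi$ is the Hopf line bundle, and the transfer of $1$ is $2+(\xi-1)$. This gives the assertions on $\Pi_2$.

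By Arone and Mahowald~\cite{AM}, $D_n$ of an odd sphere is $K(1)$-acyclic for $n>2$. This proves~1). The $EHP$ sequence~\cite[\S2.1]{Behrens} gives equivalences $D_{2m+1}(S^j)\simeq\Omega D_{2m+1}(S^{j+1})$ and fibre sequences
$$
D_{2m}(S^j)\to\Omega D_{2m}(S^{j+1})\to\Omega D_m(S^{2j+1}).
$$
Taking $j$ odd, we obtain the rest of~2) from~1).
\end{proof}

For odd $x$, put $\Psi x=2\theta x-[x,x]$. For both parities, $\Psi x$ generates the kernel of $h$ on $\Pi_2$, and its parity is opposite to that of $x$. Through the monad structure, $\Psi$ and $\theta$ become natural operations $\Pi_m\to\Pi_{2m}$, with $\theta$ defined on odd classes. They satisfy $h\Psi y=0$ and $h\theta y=(hy)^2$.

\begin{prop}\label{proposition3.2}
The modules $\Pi_n(M)$ are free, and the following hold.
\begin{enumerate}
\item[1)] $h(\Pi_n)=\fg_n(U)$, and $h$ maps the span of the iterated brackets isomorphically onto $\fl_n(U)$. We write $\iota\colon\fl_n(U)\to\Pi_n$ for the inverse.
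\item[2)] $\Psi$ is linear and factors through $h$. It induces an isomorphism from $\fg_m(U)$ onto the kernel of $h$ on $\Pi_{2m}$.
\item[3)] $h$ is injective on $\Pi_n$ for odd $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $x_1,x_2$ be free generators of the same parity. By~\eqref{eq:HM}, $\Psi(x_1+x_2)-\Psi x_1-\Psi x_2$ is a multiple of $[x_1,x_2]$. It is killed by $h$, and so it is zero. Thus $\Psi$ is additive. It is $\Z_2$-linear because every additive endomorphism of $\Z_2$ is linear.

Let $x$ be an odd generator. Substitute $x=x_1+x_2$ and take the component of bidegree $(2,2)$. This defines a linear map on $\Pi_4$. Applying $h$, we find that $\theta(x_1+x_2)=\theta x_1+\theta x_2+[x_1,x_2]$. So our map sends $\Psi\theta x$ to $\Psi[x_1,x_2]$, which is a basis element by~\eqref{eq:HM}. Hence $\Psi\theta x$ generates $\Pi_4$, and our map is injective. It sends $\Psi\Psi x$ to zero, so $\Psi\Psi x=0$. For even $x$ we have $\Psi\Psi x=0$ because $\Pi_4=0$.

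This proves the proposition in rank one. In general, \eqref{eq:HM} writes $\bigoplus_n\Pi_n$ as a sum of rank one cases indexed by the basic products $w$. It is compatible with the decompositions $\fg(U)=\bigoplus\fg(w)$ and $\fl(U)=\bigoplus\fl(w)$, and the result follows.
\end{proof}

From now on we regard $\Psi$ as defined on $\fg$. For odd $y$ and $s\geq1$, the definition and the linearity of $\Psi$ give
\begin{equation}\label{eq:theta}
\theta(2^sy)=2^{s-1}\Psi y+2^{2s-1}[y,y].
\end{equation}

\subsection{The Spectral Sequence of a Moore Module}
Fix $s\geq1$ and let $V$ be $K/2^s$ or $\Sigma K/2^s$. Filter $V$ by $F^0=V$, $F^1=$ the bottom cell and $F^2=0$. Then $\gr V$ is free on a class $v$ of filtration $0$ and a class $u$ of filtration $1$, with $d_1v=2^su$. We put $\partial v=u$.

Passing to the associated graded object commutes with tensor products and colimits. So if $M$ is a finite sum of copies of $V$, then $L_n(M)$ has a finite filtration, with a spectral sequence
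$$
E^1=\Pi_n(\gr M)\Longrightarrow\pi_*L_n(M).
$$
The differential $d_r$ raises filtration by $r$ and changes parity. The operations $\Psi$ and $\theta$ double filtration. So in odd filtration $h$ is injective and every class is a sum of brackets.

\begin{lem}\label{lemma3.3}
In this spectral sequence:
\begin{enumerate}
\item[1)] $d_1=2^s\iota\partial h$;
\item[2)] for $y\in\fg_m$, and up to a unit, $d_2\Psi y=2^s\Psi\partial y$ if $y$ is odd and $d_2\Psi y=2^{s-1}\Psi\partial y$ if $y$ is even.
\end{enumerate}
\end{lem}
\begin{proof}
1) On $M^{\otimes n}$ we have $d_1=2^s\partial$. By naturality the formula holds on brackets, and hence in odd filtration. If $x$ has even filtration, then $d_1x$ has odd filtration, and it is determined by $hd_1x=2^s\partial hx$.

2) Let $C$ be the contractible filtered module with cells $v'$ and $u'$ in filtrations $j$ and $j+1$, and with $d_1v'=u'$. Assertion~1) holds for $C$ with $s=0$. The spectral sequence of $L_2(C)$ converges to zero.

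If $v'$ is odd, its $E^1$-term has the basis $\theta v'$, $\Psi v'$, $[v',u']$, $\Psi u'$, and $d_1\theta v'=\pm[v',u']$. So $d_2\Psi v'$ is a unit multiple of $\Psi u'$. If $v'$ is even, the basis is $\Psi v'$, $[v',u']$, $[u',u']$, $\theta u'$, and $d_1[v',u']=[u',u']$. So $d_2\Psi v'$ is a unit multiple of $\theta u'$.

Let $y$ have filtration $j$, and choose $x\in\Pi_m$ of the same filtration and parity with $hx=y$. Filtered maps $C\to L_m(M)$ correspond to homotopy classes of $\gr^jL_m(M)$. So there is such a map with $v'\mapsto x$ and $u'\mapsto d_1x=2^s\iota\partial y$. Apply naturality to $L_2(C)\to L_{2m}(M)$. For odd $y$ this gives the assertion. For even $y$, equation~\eqref{eq:theta} gives, up to a unit,
$$
d_2\Psi y=2^{s-1}\Psi\partial y+2^{2s-1}\iota[\partial y,\partial y].
$$
The last term is a $d_1$-boundary, since $[\partial y,\partial y]=\partial[y,\partial y]$ and $2s-1\geq s$.
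\end{proof}

By a \emph{shift} of a filtered module we mean a suspension of it with the filtration translated.

\begin{lem}\label{lemma3.4}
\begin{enumerate}
\item[1)] Each filtered module $V^{\otimes k}$ is a sum of shifts of $V$.
\item[2)] In the spectral sequence of $L_2(V)$, the only differentials are $d_1$ and the differential $d_2$ on the multiples of $\Psi v$.
\item[3)] $2^{s+1}\pi_*L_2(V)=0$. If $v$ is even, then $\pi_*L_2(V)\cong\Z/2^{s+1}\oplus\Z/2^{s-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
1) Let $K\langle j\rangle$ be the free filtered module on a generator of filtration $j$. Up to suspension, $V$ is the cofibre of $2^s\tau$, where $\tau\colon K\langle0\rangle\to K\langle1\rangle$ is the identity on underlying modules. The map $2^s\tau\otimes V$ vanishes on the bottom cell of $V$. So it comes from a class in $\pi_1(K/2^s)=0$. Hence $V\otimes V$ splits, and we iterate.

2) The filtrations that occur are $0$, $1$ and $2$, and the $d_1$-cycles of filtration $0$ are the multiples of $\Psi v$.

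3) If $v$ is even, only filtration $2$ survives. It is generated by $\theta u$ and $\Psi u$, with the relations $2^s(2\theta u-\Psi u)=0$ and $2^{s-1}\Psi u=0$. If $v$ is odd, then $E^\infty$ is generated by $[v,u]$ in filtration $1$ and by $\Psi u$ in filtration $2$, with $2^s\Psi u=0$. Let $a$ be a class with leading term $[v,u]$. The cycle $\partial(v\otimes v)$ of $V\otimes V$ gives a class $b$ with $2^sb=0$ and with leading term $\pm2[v,u]$. Then $2a\mp b$ has filtration $2$, and so $2^{s+1}a=0$.
\end{proof}

\subsection{Polarization}
Let $n=2m$ and let $S$ be the summand of $L_n(V^{\oplus m})$ of multidegree $(2,\ldots,2)$. The diagonal $V\to V^{\oplus m}$, followed by the projection, gives a filtered map
$$
f\colon L_n(V)\to S.
$$
Let $\fg$ be the Lie ring $\fg(U)$ for $U=\pi_*\gr V$. Let $\fg^{(1)}$ and $\fg^{(2)}$ be the parts of multidegrees $(1,\ldots,1)$ and $(2,\ldots,2)$ in $\fg(U^{\oplus m})$. We also write $f$ for the maps $\fg_m\to\fg^{(1)}$ and $\fg_n\to\fg^{(2)}$ induced by the diagonal. By naturality and the linearity of $\Psi$, the map $f$ commutes with $h$, $\iota$, $\partial$ and $\Psi$.

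\begin{lem}\label{lemma3.5}
Let $g\in\fg_m$ or $g\in\fg_n$.
\begin{enumerate}
\item[1)] If $f(g)$ is divisible by $2^t$, then so is $g$. In particular, $f$ is injective.
\item[2)] If $g\in\fg_n$ and $f(g)\in\fl(U^{\oplus m})$, then $g\in\fl_n$.
\end{enumerate}
\end{lem}
\begin{proof}
In the tensor algebra, $f$ sends a word to the sum of its colourings with the given multidegree. So it is injective modulo $2$. Since $\fg$ is a summand of the tensor algebra, this proves~1). For~2), write $g\equiv y^2$ modulo $\fl$, with $y\in\fl_m$ odd. Then $f(g)\equiv f(y)^2$ modulo $\fl$. By~\eqref{eq:square}, $f(y)$ is divisible by $2$. Hence so is $y$, and $g\in\fl_n$.
\end{proof}

\begin{thm}\label{theorem3.6}
For even $n$, the map $f_*\colon\pi_*L_n(V)\to\pi_*S$ is injective. For odd $n$, the map $h_*\colon\pi_*L_n(V)\to\pi_*V^{\otimes n}$ is injective. In both cases $2^{s+1}\pi_*L_n(V)=0$.
\end{thm}
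\begin{proof}
Call a class in $E^1$ a \emph{boundary} if it becomes zero on some later page. A nonzero homotopy class has a leading term that is not a boundary. If the class maps to zero, then the image of this leading term is a boundary. So it is enough to show that a class $x\in E^1$, homogeneous in filtration and parity, is a boundary whenever its image is one.

Let $n$ be odd. If $hx$ is a boundary, then $hx\in2^s\partial T(U)$. Hence $hx=2^sg$ for a cycle $g\in\fg_n=\fl_n$. By Lemma~\ref{lemma2.4}, $g\in\partial\fg_n$. Since $h$ is injective, $x$ is a $d_1$-boundary.

Now let $n=2m$. By~\eqref{eq:HM}, $S$ is a sum of copies of $V^{\otimes n}$ and of $L_2(V^{\otimes m})$. By Lemma~\ref{lemma3.4}, it is therefore a sum of shifts of $V$ and of second Lie powers of shifts of $V$. So $2^{s+1}\pi_*S=0$. By Lemmas~\ref{lemma3.3} and~\ref{lemma3.4}, the boundaries in $E^1(S)$ lie in
\begin{equation}\label{eq:bound}
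2^s\iota\partial\fg^{(2)}\ +\ 2^{s-1}\Psi\partial(\fg^{(1)})^{\rm even}\ +\ 2^s\Psi\partial(\fg^{(1)})^{\rm odd}.
\end{equation}
As $n$ is even, the parity of a word of length $n$ is the parity of its filtration. So the classes in the first term of~\eqref{eq:bound} have the parity of their filtration. The other two terms lie in even filtration, and they are even and odd respectively. Suppose that $f(x)$ is a boundary. There are three cases.

\smallskip
\noindent\emph{Case 1: $x$ has odd filtration.} Then $f(x)\in2^s\iota\partial\fg^{(2)}$. By Lemma~\ref{lemma3.5}, $hx=2^sg$ for a cycle $g$, and $g\in\fl_n$ since its filtration is odd. We conclude as for odd $n$.

\smallskip
\noindent\emph{Case 2: $x$ is even and has even filtration.} Write
$$
f(x)=2^s\iota\partial w+2^{s-1}\Psi z,
$$
where $w\in\fg^{(2)}$ and $z\in\fg^{(1)}$ is an odd cycle. Applying $h$ gives $f(hx)=2^s\partial w$. By Lemma~\ref{lemma3.5}, $hx=2^sg$ with $f(g)=\partial w$, and $g$ is a cycle in $\fl_n$. By Lemma~\ref{lemma2.4}, $2^s\iota g$ is a $d_1$-boundary.

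The difference $x-2^s\iota g$ is killed by $h$. So it equals $\Psi a$ for an odd $a\in\fg_m$, and $f(a)=2^{s-1}z$. Hence $a=2^{s-1}a'$ for an odd cycle $a'$, which lies in $\fl_m$ because it is odd. By Lemma~\ref{lemma2.4}, $a'=\partial y$ for an even $y\in\fg_m$. Then $\Psi a=2^{s-1}\Psi\partial y$ is a boundary by Lemma~\ref{lemma3.3}.

\smallskip
\noindent\emph{Case 3: $x$ is odd and has even filtration.} This part of $E^1$ is killed by $h$, consists of $d_1$-cycles and contains no nonzero $d_1$-boundary. So this part of $E^2$ is torsion free. We have $x=\Psi a$, where $f(a)$ is $2^s$ times a cycle. Hence $a=2^s\sigma$ for an even cycle $\sigma\in\fg_m$.

The element $\sigma$ need not lie in $\partial\fg_m$. But $2\sigma\in\fl_m$, so Lemma~\ref{lemma2.4} gives $2\sigma=\partial y$ for an odd $y\in\fl_m$. The element $[\sigma,y]$ is a cycle in $\fl_n$, so $[\sigma,y]=\partial g$ for some $g\in\fg_n$. Put
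$$
\gamma=\theta(\iota y)-\iota(2g).
$$
Then $\partial h\gamma=\partial(y^2)-2\partial g=0$, and so $\gamma$ is a $d_1$-cycle. Moreover
$$
2\gamma=\Psi y+\iota z,\qquad z=[y,y]-4g,
$$
where $z$ is a cycle in $\fl_n$. By Lemma~\ref{lemma2.4}, $2^s\iota z$ is a $d_1$-boundary, and so $2^sd_2\iota z=0$. The target of this differential is torsion free, and hence $d_2\iota z=0$. Therefore, up to a unit,
$$
2d_2\gamma=d_2\Psi y=2^s\Psi(2\sigma)=2x.
$$
Dividing by $2$, we find that $x$ is a $d_2$-boundary.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem1.5}}\label{subsection3.4}
\begin{proof}
By Lemma~\ref{lemma2.1}, it is enough to show that $p^{r+1}\pi_*L_n(M)=0$.

First let $M$ be $K/p^s$ or $\Sigma K/p^s$ with $s\leq r$. For $p=2$, apply Theorem~\ref{theorem3.6}. For odd $p$, Neisendorfer~\cite{N} proved that the $p^{s+1}$-power map on $\Omega^2P^k(p^s)$ is null homotopic for $k\geq3$. So $p^{s+1}$ annihilates $\Phi P^k(p^s)$. For large $k$ of a suitable parity, Theorem~\ref{theorem2.3} makes $\Sigma L_n(M)$ a retract of $K\Phi P^k(p^s)$.

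In general, $M$ is a sum of such modules by Lemma~\ref{lemma2.1}. Since $L_n$ preserves filtered colimits, we may assume that the sum is finite. By~\eqref{eq:HM}, $L_n(M)$ is a sum of the $n$-th Lie powers of the summands and of modules $L_j(M^w)$ with $j<n$. Each $M^w$ is annihilated by $p^r$. The theorem follows by induction on $n$.
\end{proof}

\section{Further Properties of the Functor $K\Phi$}\label{section4}
By~\cite{Adams} and the Freudenthal theorem, $P^m(p^r)$ has a $v_1$-self map when $m$ is large. The Adams map $P^{m+8}(2)\to P^m(2)$ exists for $m\geq11$.

\begin{lem}\label{lemma4.1}
Suppose that $P^m(p^r)$ has a $v_1$-self map. Then
$$
e(P^n(p^r)\wedge A)\leq r+1
$$
for every $n\geq m+2$ and every pointed $CW$-complex $A$.
\end{lem}
\begin{proof}
Since $\Phi$ preserves filtered colimits, we may assume that $A$ is finite, by Lemma~\ref{lemma2.1} and the remark after it. We may also replace $A$ by $A\vee S^0$, of which it is a retract. Then $P^{n-2}(p^r)\wedge A$ has type $1$ and has a $v_1$-self map. Its smash product with $K$ is annihilated by $p^r$. Now apply Theorems~\ref{theorem2.3} and~\ref{theorem1.5}.
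\end{proof}

For a connected space $Y$ and a bracket $w$ of length $|w|$, let $W_w\colon\Sigma Y^{(|w|)}\to\Sigma Y$ be the corresponding iterated Whitehead product of the identity map.

\begin{lem}\label{lemma4.2}
For any map $g\colon\Sigma Y\to Z$ and any $r\geq0$,
$$
e(g)\leq r+\max\Big\{e(g\circ[p^r]),\ \sup_{|w|\geq2}e(g\circ W_w)\Big\}.
$$
\end{lem}
\begin{proof}
Let $q=p^r$. By the Hilton--Milnor theorem, the loop space of a wedge of $q$ copies of $\Sigma Y$ is the weak product of the spaces $\Omega\Sigma Y^{(|w|)}$, one for each basic product $w$. The factors are included by looped Whitehead products. Since $\Phi$ preserves finite limits and filtered colimits,
$$
K\Phi\Big(\bigvee^q\Sigma Y\Big)\simeq\bigoplus_wK\Phi\,\Sigma Y^{(|w|)}.
$$
The map $[q]$ is the pinch map into this wedge followed by the folding map. The components of the pinch map on the $q$ summands of length one are identity maps. The folding map restricts to $K\Phi(W_w)$ on the summand indexed by $w$, up to a permutation of the smash factors. Hence $K\Phi([q])-q\cdot\id$ factors through the sum of the maps $K\Phi(W_w)$ with $|w|\geq2$. Compose with $K\Phi(g)$.
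\end{proof}

\section{Proofs of Theorems~\ref{theorem1.1},~\ref{theorem1.2} and~\ref{theorem1.3}}\label{section5}

\begin{proof}[Proof of Theorem~\ref{theorem1.2}]
Let $Y=\Sigma X$ and let $e_k=\sup_{j\geq k}e(\Sigma Y^{(j)})$. The map $[p^r]$ is null on each $\Sigma Y^{(j)}$. So Lemma~\ref{lemma4.2} gives
$$
e_k\leq r+e_{2k}.
$$
The cofibre of $[p^r]$ on $\Sigma^2X$ is $P^3(p^r)\wedge X$, and it has $\Sigma^2X$ as a retract. Hence $\Sigma Y^{(j)}$ is a retract of $P^{j+2}(p^r)\wedge X^{(j)}$. Choose $m$, depending only on $p$ and $r$, such that $P^m(p^r)$ has a $v_1$-self map. Then $e_m\leq r+1$ by Lemma~\ref{lemma4.1}. Therefore
\begin{equation}\label{eq:uniform}
e(\Sigma^2X)\leq r\lceil\log_2m\rceil+r+1,
\end{equation}
and Lemma~\ref{lemma2.2} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.1}]
Assertion~2) follows from Lemmas~\ref{lemma4.1} and~\ref{lemma2.2}, with $m=11$ and $r=1$.

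For~1), recall that $4$ annihilates the identity map of $P^n(2)$ for $n\geq3$. We first show that
\begin{equation}\label{eq:ten}
e(P^4(2)\wedge A)\leq10
\end{equation}
for every $A$. Let $Y=P^3(2)\wedge A$ and define $e_k$ as in the preceding proof. Then $e_k\leq2+e_{2k}$. The space $\Sigma Y^{(j)}$ has the form $P^{j+3}(2)\wedge A'$, so $e_{16}\leq2$ by Lemma~\ref{lemma4.1}. This gives~\eqref{eq:ten}, which covers $P^n(2)$ for all $n\geq4$.

The space $P^3(2)$ is not a double suspension, and it needs a further argument. Let $Y=\RP^2$ and let $o_k=\sup_{|w|\geq k}e(W_w)$, where the bracket of length one is the identity map. Composing $W_w$ with an iterated Whitehead product of the identity of its source gives an iterated Whitehead product of at least twice the length. So Lemma~\ref{lemma4.2} gives $o_k\leq2+o_{2k}$.

Let $|w|\geq5$. Up to order, $w=[w_1,w_2]$ with $k=|w_1|\geq3$. Iterated Whitehead products of length at least $3$ of the identity of $S^2$ vanish. So the adjoint $Y^{(k)}\to\Omega\Sigma Y$ of $W_{w_1}$ is null on the bottom cell, and it factors through $D=Y^{(k)}/S^k$. This complex is $k$-connected of dimension $2k$, and hence $D\simeq\Sigma D'$ for some $D'$. By the naturality of Samelson products, $W_w$ factors through
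$$
\Sigma D\wedge Y^{(|w_2|)}\simeq P^4(2)\wedge D'\wedge Y^{(|w_2|-1)}.
$$
Thus $o_8\leq10$ by~\eqref{eq:ten}, and $e(P^3(2))\leq o_1\leq16$. Lemma~\ref{lemma2.2} now gives the bound $2^{34}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem1.3}]
Let $Y=\Sigma X$. An elliptic suspension is rationally a point or a sphere. In the first case the group $[\Sigma Y,\Sigma Y]$ is finite, and Theorem~\ref{theorem1.2} applies. So let $\Sigma Y$ be rationally $S^n$, where $n\geq2$.

We first bound $e(W_w)$ uniformly for $|w|\geq3$. For $k\geq3$, the group $[\Sigma Y^{(k)},\Sigma Y]$ is finite, because $\pi_{k(n-1)+1}(S^n)$ is finite. Choose a power $q$ of $p$ that annihilates this group for $k=3$ and $k=4$. Every $w$ with $|w|\geq3$ contains a bracket $w_0$ of length $k=3$ or $4$. The adjoint of $W_{w_0}$ factors through the cofibre $P^{k+1}(q)\wedge X^{(k)}$ of $[q]$ on $Y^{(k)}$. Hence $W_w$ factors through
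$$
P^{k+2}(q)\wedge X^{(k)}\wedge Y^{(|w|-k)}.
$$
This is a double suspension whose identity map is annihilated by $q^2$. So~\eqref{eq:uniform} bounds $e(W_w)$ independently of $w$.

Now let $Y'$ be $Y$ or $Y^{(2)}$. Then $\Sigma Y'$ is a finite double suspension and is rationally a sphere $S^{n'}$. The group $[\Sigma Y',\Sigma Y']$ has rank one, and there are rational equivalences $\Sigma Y'\to S^{n'}\to\Sigma Y'$. So some $[p^t]$ on $\Sigma Y'$ factors through $S^{n'}$.

We have $e(S^{n'})<\infty$. Indeed, $\Phi$ of an odd sphere is the localization of a finite torsion spectrum by theorems of Mahowald and Thompson (see~\cite{Kuhn}), and even spheres follow from the $EHP$ sequence.

Applying Lemma~\ref{lemma4.2} to the Whitehead square $g\colon\Sigma Y^{(2)}\to\Sigma Y$, we obtain $e(g)<\infty$. Thus $e(W_w)$ is bounded uniformly for $|w|\geq2$. Applying Lemma~\ref{lemma4.2} again, to the identity of $\Sigma Y$, we obtain $e(\Sigma Y)<\infty$. Lemma~\ref{lemma2.2} completes the proof.
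\end{proof}

Corollary~\ref{corollary1.4} follows from these three theorems and~\eqref{eq:periodic}.

\section{Examples}\label{section6}
The bound in Theorem~\ref{theorem1.5} is attained at $p=2$, by assertion~3) of Lemma~\ref{lemma3.4}. In particular, for odd $n\geq13$, the group $\pi_*K\Phi P^n(2)$ has exponent exactly $4$.

Case~3 in the proof of Theorem~\ref{theorem3.6} first occurs in an essential way for $n=4$. Let $v$ be even. With the notation of Lemma~\ref{lemma2.4}, we have $\partial e_2=2u^2$. So $\sigma=u^2$ is a cycle in $\fg_2$ that is not a boundary. The $E^1$-term for $L_4(V)$ has the basis
$$
e_4;\qquad[e_1,e_3],\ [e_2,e_2],\ \theta e_2;\qquad t=[e_1,[e_1,e_2]];\qquad\Psi\sigma
$$
in filtrations $1$, $2$, $3$ and $4$ respectively. By~\eqref{eq:de},
$$
\partial e_4=4[e_1,e_3]+3[e_2,e_2],\qquad\partial[e_1,e_3]=-3t,\qquad\partial(e_2^2)=2t.
$$
So $\gamma=\theta e_2+\frac23[e_1,e_3]$ is a $d_1$-cycle, and $d_2\gamma=2^s\Psi\sigma$ up to a unit. The differential on $\Psi e_2$ alone would only kill $2^{s+1}\Psi\sigma$. The class $2^s\Psi\sigma$ polarizes to a boundary, so the differential on $\gamma$ is needed for injectivity. The $E^\infty$-term is a sum of three copies of $\Z/2^s$, generated by $\partial e_4$, $t$ and $\Psi\sigma$.

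Finally, the reduced rational homology of a real projective space or a lens space has rank at most one. So Theorem~\ref{theorem1.3} gives

\begin{cor}\label{corollary6.1}
Let $X$ be a real projective space or a lens space of finite dimension, and let $k\geq2$. Then the $v_1$-periodic homotopy groups of $\Sigma^kX$ have an exponent at every prime.
\end{cor}

\noindent{\bf Note.} The argument for $P^3(2)$ uses the vanishing of long Whitehead products on the bottom cell. We do not know whether Theorem~\ref{theorem1.3} holds for all elliptic single suspensions, or for all elliptic complexes.

\begin{thebibliography}{99}
\bibitem{Adams} J. F. Adams, \textsl{On the groups $J(X)$, IV}, Topology \textbf{5} (1966), 21--71.
\bibitem{AB} G. Arone and L. Brantner, \textsl{The action of Young subgroups on the partition complex}, Publ. Math. IH\'ES \textbf{133} (2021), 47--156.
\bibitem{AM} G. Arone and M. Mahowald, \textsl{The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres}, Invent. Math. \textbf{135} (1999), 743--788.
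\bibitem{Barratt} M. G. Barratt, \textsl{Spaces of finite characteristic}, Quart. J. Math. Oxford \textbf{11} (1960), 124--136.
\bibitem{Behrens} M. Behrens, \textsl{The Goodwillie tower and the EHP sequence}, Mem. Amer. Math. Soc. \textbf{218} (2012), no.~1026.
\bibitem{Bousfield} A. K. Bousfield, \textsl{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2391--2426.
\bibitem{Brantner} L. Brantner, \textsl{The Lubin--Tate theory of spectral Lie algebras}, Ph.D. thesis, Harvard University, 2017.
\bibitem{Ching} M. Ching, \textsl{Bar constructions for topological operads and the Goodwillie derivatives of the identity}, Geom. Topol. \textbf{9} (2005), 833--933.
\bibitem{Cohen} F. R. Cohen, \textsl{A course in some aspects of classical homotopy theory}, Lecture Notes in Math. \textbf{1286}, Springer, 1987, 1--92.
\bibitem{CMN} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, \textsl{Torsion in homotopy groups}, Ann. of Math. \textbf{109} (1979), 121--168.
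\bibitem{CW} F. R. Cohen and J. Wu, \textsl{A remark on the homotopy groups of $\Sigma^n\RP^2$}, Contemp. Math. \textbf{181} (1995), 65--81.
\bibitem{Heuts} G. Heuts, \textsl{Lie algebras and $v_n$-periodic spaces}, Ann. of Math. \textbf{193} (2021), 223--301; arXiv:1803.06325.
\bibitem{Heuts2} G. Heuts, \textsl{Lie algebra models for unstable homotopy theory}, in Handbook of Homotopy Theory, CRC Press, 2020; arXiv:1907.13055.
\bibitem{Kuhn} N. J. Kuhn, \textsl{A guide to telescopic functors}, Homology Homotopy Appl. \textbf{10} (2008), no.~3, 291--319.
\bibitem{N} J. A. Neisendorfer, \textsl{The exponent of a Moore space}, in Algebraic Topology and Algebraic $K$-Theory, Ann. of Math. Stud. \textbf{113} (1987), 35--71.
\bibitem{Theriault} S. D. Theriault, \textsl{Homotopy exponents of mod $2^r$ Moore spaces}, Topology \textbf{47} (2008), 369--398.
\bibitem{Thompson} R. D. Thompson, \textsl{Unstable $v_1$-periodic homotopy groups of a Moore space}, Proc. Amer. Math. Soc. \textbf{107} (1989), 833--845.
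\bibitem{Wu} J. Wu, \textsl{On co-$H$-maps to the suspension of the projective plane}, arXiv:math/0112220.
\bibitem{YH} J. Yang, Y. Hirato, J. Lee, T. Miyauchi, J. Mukai and M. Ohara, \textsl{The art of Toda brackets: a journey through the homotopy groups of $SO(n)$ in degrees 23--29}, arXiv:2610.28447.
\end{thebibliography}

\end{document}
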